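\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\TT}{{\mathbb T}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The Kreiss condition and the mean ergodic theorem]{The Kreiss resolvent condition, functional calculus and the mean ergodic theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Starting from problems of Cohen et al. \cite{CCEL}, we study the functional calculus and the ergodic averages of Kreiss bounded operators. We prove that a Kreiss bounded $T$ on a superreflexive space satisfies $\|f(T)\|\le |f(1)|+CV_p(f)$ for some $p>1$, where $V_p(f)$ is the $p$-variation of the analytic function $f$ on the unit circle. We deduce that in Hilbert spaces, and in all superreflexive spaces, every Kreiss bounded operator is uniformly Kreiss bounded and mean ergodic. Even its Ces\`aro means of some order $\alpha<1$ converge, and its averages satisfy a variational inequality. Conversely, if every Kreiss bounded operator on every closed subspace of $X$ is mean ergodic, then $X$ is superreflexive. On a reflexive space, a Kreiss bounded operator is mean ergodic if and only if it is Ces\`aro bounded.
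\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}

An operator $T$ on a Banach space $X$ is {\it mean ergodic} if the averages $M_n(T):=\frac1n\sum_{k=0}^{n-1}T^k$ converge strongly. It is then {\it Ces\`aro bounded}, i.e. $\sup_n\|M_n(T)\|<\infty$. Power-bounded operators on reflexive spaces are mean ergodic. Fonf, Lin and Wojtaszczyk \cite{FLW} showed that reflexivity is the right hypothesis: $X$ is reflexive if and only if every power-bounded operator on every closed subspace of $X$ is mean ergodic.

Our aim is to determine when power-boundedness can be replaced in the mean ergodic theorem by a first order estimate of the resolvent. The answer comes from an inequality of von Neumann type for the operators which satisfy that estimate. The results are described in Subsection \ref{overview}. All spaces are complex.

\subsection{The Kreiss resolvent condition}

Let $\DD$ be the open unit disk, $\TT$ its boundary, and $R(\lambda,T):=(\lambda I-T)^{-1}$. The operator $T$ is {\it Kreiss bounded} if $\sigma(T)\subset\overline\DD$ and, for some $K\ge1$,
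\begin{equation}\label{KRC}
\|R(\lambda,T)\|\le \frac K{|\lambda|-1}\qquad |\lambda|>1 .
\end{equation}
It is {\it uniformly Kreiss bounded} if all the partial sums of $\sum_{k\ge0}\lambda^{-k-1}T^k$ obey a common bound of this form. By Montes-Rodr\'\i guez et al. \cite{MSZ}, this is equivalent to
\begin{equation}\label{UKB}
\sup_{\gamma\in\TT}\ \sup_{n\ge1}\|M_n(\gamma T)\|<\infty .
\end{equation}

In a general Banach space \eqref{KRC} gives $\|T^n\|=O(n)$ and $\|M_n(T)\|=O(\log n)$, and both rates are attained (Shields \cite{Sh}, Strikwerda and Wade \cite{SW}). The first rate has been improved under geometric assumptions. Cohen, Cuny, Eisner and Lin \cite{CCEL}, and independently Bonilla and M\"uller \cite{BM}, obtained $O(n/\sqrt{\log n})$ in Hilbert spaces. Cuny \cite{Cu} gained a power of $\log n$ in UMD spaces, and Arnold \cite{Ar1} recently reached $O(n^{1-\eps})$ in these spaces, with $\eps$ depending on $K$ and $X$. Such estimates give mean ergodicity once Ces\`aro boundedness is assumed, as was first shown in Hilbert space, under \eqref{UKB}, by Berm\'udez et al. \cite{BBMP}. They do not bound the averages.

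Under \eqref{KRC} alone, it is proved in \cite[Section 5]{CCEL} that on a reflexive space the Ces\`aro means of every order $\alpha>1$ converge strongly. We shall use the following result from the same section. {\it If $T$ is Kreiss bounded on a reflexive space $X$, and $F(T):=\ker(I-T)$, then
\begin{equation}\label{dec}
X=F(T)\oplus\overline{(I-T)X},
\end{equation}
and as $s\to1^+$ the Abel means $(s-1)R(s,T)$ converge strongly to the corresponding projection on $F(T)$.}

The order $\alpha=1$ was left open. Problem 6 of \cite{CCEL} asks for a Kreiss bounded operator on a reflexive space which is not mean ergodic, and whether one exists on a Hilbert space. The main question of Problem 5 there is whether \eqref{UKB} implies mean ergodicity in every reflexive space.

\subsection{Functional calculus and $p$-variation}

For $1\le p<\infty$, the {\it $p$-variation} of a function $f$ on $\TT$ is
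$$
V_p(f):=\sup\Big\{\Big(\sum_{j=1}^m|f(\e^{it_j})-f(\e^{it_{j-1}})|^p\Big)^{1/p}:\ t_0<\dots<t_m\le t_0+2\pi\Big\}.
$$
It is defined in the same way on an interval. Clearly
\begin{equation}\label{interp}
V_p(f)\le V_s(f)^{s/p}\,(2\|f\|_\infty)^{1-s/p}\qquad 1\le s<p .
\end{equation}
We write $A(\DD)$ for the disk algebra.

The space $X$ is {\it superreflexive} if every Banach space finitely representable in $X$ is reflexive. Hilbert spaces, $L^r$ spaces with $1<r<\infty$ and UMD spaces are superreflexive, and the property passes to closed subspaces, duals and finite direct sums \cite{Pi}. By Enflo's theorem \cite{En}, a superreflexive space has an equivalent norm which is {\it uniformly convex}, i.e.
$$
\delta_X(t):=\inf\{1-\|u+v\|/2:\ \|u\|,\|v\|\le1,\ \|u-v\|\ge t\}>0\qquad 0<t\le2 .
$$
Replacing this norm by $\sup_{\gamma\in\TT}\|\gamma x\|$, we may assume that it is a complex norm.

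Vitse \cite{Vi} proved that in any Banach space \eqref{KRC} implies $\|r(T)\|\le\frac{16}\pi K(\deg r+1)\|r\|_\infty$ for rational $r\in A(\DD)$. In superreflexive spaces more is known when $T$ has a spectral decomposition on $\TT$, because the inequalities of Gurarii and Gurarii \cite{GG} and James \cite{Ja} for basic sequences then apply. In this way Berkson \cite{Be} obtained a $V_p$ calculus for trigonometrically well-bounded operators, and Nikolski \cite{Ni} obtained power bounds, sublinear in the dimension, for Kreiss bounded matrices with unimodular spectrum. A general Kreiss bounded operator has no such decomposition.

\subsection{Overview}\label{overview}

Our main result, Theorem \ref{calculus}, states that a Kreiss bounded operator on a superreflexive space satisfies
$$
\|f(T)\|\le|f(1)|+C\,V_p(f)\qquad f\in A(\DD),\ V_p(f)<\infty,
$$
for some $p>1$. It is essential that $p>1$: the functions $\frac1n\sum_{k<n}z^k$ have variation of order $\log n$, but bounded $p$-variation.

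In Section 2 we prove a sublinear version of Vitse's estimate. We use the convexity argument of \cite{GG}, \cite{Ja}, with a single well placed resolvent in the role of a spectral projection. In Section 3 we approximate analytic functions of finite $p$-variation by rational functions, and deduce the main result. In Section 4 we show that on superreflexive spaces \eqref{KRC} implies \eqref{UKB} and the mean ergodic theorem, in a quantitative form and also for $C_0$-semigroups. To our knowledge the calculus and these ergodic theorems are new even in Hilbert space. In Section 5 we show that they characterize superreflexivity, and we settle the case of reflexive spaces. This solves Problem 6 of \cite{CCEL}, and answers the main question of Problem 5 positively. Section 6 contains some open problems.

\section{Rational functions of operators on uniformly convex spaces}

In this section $X$ is uniformly convex. The disk plays no special role, so we fix a compact convex set $E\subset\C$ with more than one point, and put $\Omega:=\C\setminus E$ and $d(\lambda):=\dist(\lambda,E)$. We assume that $\sigma(T)\subset E$ and that, for some $K\ge1$,
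\begin{equation}\label{KE}
\|R(\lambda,T)\|\le K/d(\lambda)\qquad\lambda\in\Omega .
\end{equation}

\begin{theo}\label{rational}
There exists $\eps\in(0,1)$, depending only on $\delta:=\delta_X(1/(4K))$, with the following property. Let $r_j=P_j/Q$, $1\le j\le m$, where $P_j$ and $Q$ are polynomials of degree at most $n$ and $Q$ has no zero in $E$. Then for all $x_1,\dots,x_m\in X$,
$$
\Big\|\sum_{j=1}^m r_j(T)x_j\Big\|\le 864\,K(n+1)^{1-\eps}\max_{z\in E}\Big\|\sum_{j=1}^m r_j(z)x_j\Big\| .
$$
Moreover, $\eps\ge c_0\delta$ with an absolute constant $c_0>0$.
\end{theo}

We will prove the theorem after a lemma and a proposition. We work with the Cauchy--Green formula, as in Dyn'kin's calculus \cite{Dy1}. Let $dA$ be the area measure divided by $\pi$. For $g:\C\to X$ smooth and compactly supported, put
$$
\hat g(z):=\int\frac{g(\lambda)}{z-\lambda}\,dA(\lambda).
$$
This is the unique smooth solution of $\dbar\hat g=g$ which vanishes at infinity. For $g\in\mathcal G:=C_c^\infty(\Omega;X)$ we define
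$$
Ug:=\int(T-\lambda I)^{-1}g(\lambda)\,dA(\lambda),\qquad
a(g):=\int\frac{\|g\|}{d}\,dA,\qquad b(g):=\sup_{z\in\C}\|\hat g(z)\| .
$$
By \eqref{KE}, $\|Ug\|\le Ka(g)$. The next lemma is the usual bound for Vitushkin's localization operator (see \cite{Gam}).

\begin{lem}\label{local}
Let $h:\C\to\C$ be smooth and bounded, with $\dbar h$ supported in a disk of radius $\rho$. Then $b(hg)\le(\|h\|_\infty+2\rho\|\dbar h\|_\infty)\,b(g)$ for every $g\in\mathcal G$.
\end{lem}
\begin{proof}
The function $h\hat g$ vanishes at infinity and $\dbar(h\hat g)=hg+\hat g\,\dbar h$. Hence
$$
\widehat{hg}(z)=h(z)\hat g(z)-\int\frac{\hat g(\lambda)\,\dbar h(\lambda)}{z-\lambda}\,dA(\lambda).
$$
The integral of $|z-\lambda|^{-1}dA(\lambda)$ over a disk of radius $\rho$ is at most $2\rho$.
\end{proof}

Note that the constant in the lemma does not change when $h$ is composed with a nonconstant complex affine map.

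\begin{prop}\label{core}
There exists $\eps\in(0,1)$, depending only on $\delta$ and with $\eps\ge c_0\delta$, such that
$$
\|Ug\|\le4K\,a(g)^{1-\eps}\,b(g)^{\eps}\qquad\forall g\in\mathcal G .
$$
\end{prop}
\begin{proof}
Since $\delta_X(t)\le t/2$, we have $\delta\le1/8$. Call a pair $(C_1,C_2)$, with $C_1>0$ and $C_2\ge K$, {\it admissible} if
$$
\|Ug\|\le C_1a(g)+C_2b(g)\qquad\forall g\in\mathcal G .
$$
The pair $(K,K)$ is admissible. We will find absolute constants $c\in(0,1/2)$ and $L\ge1$ such that
\begin{equation}\label{step}
(C_1,C_2)\text{ admissible}\ \Longrightarrow\ \big((1-2c\delta)C_1,\ 17LC_2\big)\text{ admissible}.
\end{equation}
Fix an admissible pair and $g\in\mathcal G$, $g\neq0$. Write $a=a(g)$ and $b=b(g)$.
\smallskip

{\it Step 1: choice of a scale.} The measure $d\nu:=(\|g\|/d)\,dA$ has mass $a$, bounded density and compact support. Let $\nu^*(r)$ be the supremum of the measures of the disks $D(z,r)$. There is $r>0$ with $\nu^*(r)\le a/2<\nu^*(2r)$. A disk of radius $2r$ can be covered by $N_0>1$ disks of radius $r/200$, with $N_0$ absolute. Hence some disk of radius $r/200$ has measure at least $ca$, where $c:=1/(2N_0)$. Pick $\lambda_0\in\Omega$ in that disk, and put $\rho:=r/100$. Then
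\begin{equation}\label{masses}
\nu(D(\lambda_0,\rho))\ge ca,\qquad \nu(\C\setminus D(\lambda_0,100\rho))\ge a/2\ge ca .
\end{equation}

Let $\gamma\in\TT$ be the direction from the nearest point of $E$ to $\lambda_0$. Put
$$
w:=\frac{\lambda-\lambda_0}{\rho\gamma},\qquad \mu:=\lambda_0+10\rho\gamma,\qquad
\psi(\lambda):=\frac{\mu-\lambda_0}{\mu-\lambda}=\frac{10}{10-w}.
$$
By convexity $d(\mu)\ge10\rho$, so $P:=\psi(T)=(\mu-\lambda_0)R(\mu,T)$ has norm at most $K$. Also
\begin{equation}\label{sep}
|1-\psi|\le1/4\ \text{ for }|w|\le2,\qquad|\psi|\le1/4\ \text{ for }|w|\ge50 .
\end{equation}

{\it Step 2: splitting of $g$.} Fix once and for all a smooth $\chi:\C\to[0,1]$, equal to $1$ for $|w|\le1$ and to $0$ for $|w|\ge2$. Put $h_1:=\chi(w)$ and $h_2:=1-\chi(w/50)$. By \eqref{masses} there are $\theta_1,\theta_2\in(0,1]$ such that the functions $g_i:=\theta_ih_ig$ satisfy $a(g_i)=ca$. Since $h_1$ and $h_2$ have disjoint supports, $g_0:=g-g_1-g_2$ satisfies $a(g_0)=(1-2c)a$.

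Each of $h_1$, $h_2$, $(1-\psi)h_1$, $\psi h_2$ is a fixed bounded smooth function of $w$, holomorphic for $|w|>100$. By Lemma \ref{local}, there is an absolute $L\ge1$ such that
\begin{equation}\label{bs}
b(g_0),\ b(g_1),\ b(g_2),\ b((1-\psi)g_1),\ b(\psi g_2)\ \le\ Lb .
\end{equation}

{\it Step 3: uniform convexity.} Put $u:=Ug_1$, $v:=Ug_2$ and $M:=cC_1a+8LC_2b$. By admissibility $\|u\|,\|v\|\le M$. The functions $g_1$ and $g_2$ vanish near $\mu$, and the resolvent identity gives
$$
PUg_i=U(\psi g_i)+P\hat g_i(\mu)\qquad i=1,2 .
$$
Using admissibility, \eqref{sep}, \eqref{bs} and $K\le C_2$, we obtain
$$
\|u-Pu\|\le\|U((1-\psi)g_1)\|+KLb\le\tfrac14cC_1a+2LC_2b=M/4 .
$$
In the same way $\|Pv\|\le M/4$.

If $\|u-v\|\ge M/(4K)$, then $\|u+v\|\le2(1-\delta)M$ by the definition of $\delta$. Otherwise
$$
\|u\|\le\|u-Pu\|+\|P(u-v)\|+\|Pv\|\le3M/4 ,
$$
and again $\|u+v\|\le7M/4\le2(1-\delta)M$. In both cases
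$$
\|Ug\|\le(1-2c)C_1a+LC_2b+2(1-\delta)M\le(1-2c\delta)C_1a+17LC_2b ,
$$
which proves \eqref{step}.
\smallskip

{\it Step 4: iteration.} Put $q:=1-2c\delta>1/2$ and $\Lambda:=17L$. By \eqref{step}, $\|Ug\|\le K(q^na+\Lambda^nb)$ for every $n\ge0$. Define $\eps\in(0,1)$ by $q=(\Lambda/q)^{-\eps}$. Then $\eps\ge2c\delta/\log(2\Lambda)$. If $a<b$, the assertion follows from $\|Ug\|\le Ka$. If $a\ge b$, choose $n\ge0$ with $(\Lambda/q)^n\le a/b<(\Lambda/q)^{n+1}$. Then $\Lambda^nb\le q^na$ and $q^{n+1}\le(b/a)^\eps$, so $\|Ug\|\le2Kq^na\le4Ka^{1-\eps}b^\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rational}]
Put $F(z):=\sum_jr_j(z)x_j$, and assume that $\|F\|\le1$ on $E$. We cut $F$ off along level lines of a Blaschke product, an idea of Dyn'kin \cite{Dy2}.

Let $\Phi$ map $\Omega$ conformally onto $\{|w|>1\}$, with $\Phi(\infty)=\infty$. Let $B$ be a Blaschke product of degree $n+1$ whose poles are the images under $\Phi$ of the zeros of $Q$, with their multiplicities, and $\infty$, with multiplicity $n+1-\deg Q$. Put $G:=B\circ\Phi$. Then $F/G$ is holomorphic in $\Omega$ and vanishes at infinity, and $|G|\to1$ at the boundary of $E$. By the maximum principle $\|F\|\le|G|$ in $\Omega$.

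Let $\omega$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty]$, with $|\omega'|\le2$. Define $H:=\omega(|G|)F$ in $\Omega$ and $H:=F$ on $E$. Then $H$ is smooth and compactly supported, and $H=F$ near $E$. Hence $g:=\dbar H$ belongs to $\mathcal G$, $\hat g=H$, and $b(g)\le3$. For a contour $\Gamma$ surrounding $E$ closely, Fubini's theorem yields
$$
\sum_jr_j(T)x_j=\frac1{2\pi i}\int_\Gamma R(z,T)\hat g(z)\,dz=Ug .
$$
By Proposition \ref{core}, it is enough to show that $a(g)\le216(n+1)$.

We have $\|g\|\le3|G'|$, and $g$ vanishes outside $\Phi^{-1}(S)$, where $S:=\{w:2\le|B(w)|\le3\}$. Koebe's $1/4$ theorem, applied to $\Phi^{-1}$ on the disks $D(w,|w|-1)$, gives $d\ge(|\Phi|-1)/(4|\Phi'|)$. Changing variables, we obtain
\begin{equation}\label{CS}
a(g)\le12\int_S\frac{|B'(w)|}{|w|-1}\,dA\le12\Big(\int_S|B'|^2\,dA\Big)^{1/2}\Big(\int_S\frac{dA}{(|w|-1)^2}\Big)^{1/2}.
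\end{equation}
The first integral on the right equals $5(n+1)$, since $B$ has degree $n+1$.

For the second one, note that $B(0)=0$, so $|B(w)|\ge|w|$ for $|w|>1$, and $S\subset\{1<|w|\le3\}$. Let $s\zeta\in S$ with $s>1$ and $\zeta\in\TT$, and put $z:=\zeta/s$. Then $|B(z)|\le1/2$. If $z_j$ are the zeros of $B$, then $|1-\bar z_j\zeta|\le2|1-\bar z_jz|$ and $|B'(\zeta)|=\sum_j(1-|z_j|^2)/|1-\bar z_j\zeta|^2$. Therefore
$$
\frac34\le1-|B(z)|^2\le\sum_j\frac{(1-|z|^2)(1-|z_j|^2)}{|1-\bar z_jz|^2}\le8(s-1)|B'(\zeta)| .
$$
Integrating in polar coordinates, we get
$$
\int_S\frac{dA}{(|w|-1)^2}\le\frac3\pi\int_0^{2\pi}\frac{32}3|B'(\e^{i\theta})|\,d\theta=64(n+1).
$$
Now \eqref{CS} gives $a(g)\le12\sqrt{320}\,(n+1)\le216(n+1)$.
\end{proof}

\section{A functional calculus for Kreiss bounded operators}

In this section we prove our main result.

\begin{theo}\label{calculus}
Let $X$ be superreflexive and let $K\ge1$. There exist $p>1$ and $C>0$, depending only on $X$ and $K$, with the following property. If $T$ on $X$ satisfies \eqref{KRC}, and $f\in A(\DD)$ has finite $p$-variation, then $f(T):=\lim_{\rho\to1^-}f(\rho T)$ exists in operator norm, and
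\begin{equation}\label{Vp}
\|f(T)\|\le|f(1)|+C\,V_p(f).
\end{equation}
The map $f\mapsto f(T)$ is an algebra homomorphism which extends the polynomial calculus.
\end{theo}

We need a result on uniform rational approximation. For $p=1$, Pekarskii \cite{Pe} proved such an estimate without the logarithmic factor. The analyticity of $f$ is used in Step 2 below, to exclude abrupt transitions between two different values.

\begin{lem}\label{approx}
Let $1\le p<\infty$ and let $f\in A(\DD)$ with $V_p(f)\le1$. For every integer $m\ge2$ there is a rational function $r_m\in A(\DD)$ with
$$
\deg r_m\le Cm(\log m)^3\qquad\text{and}\qquad\|f-r_m\|_\infty\le94\,m^{-1/p},
$$
where $C$ is an absolute constant.
\end{lem}
\begin{proof}
Put $\eta:=m^{-1/p}\ge1/m$ and $\tau:=(4\log m)^{-2}<1/4$. In the first three steps we transfer $f$ to the upper half-plane by a M\"obius map.
\smallskip

{\it Step 1: a partition of $\R$.} Put $t_0:=-\infty$. Let $t_j$ be the smallest real $t>t_{j-1}$ with $|f(t)-f(t_{j-1})|=\eta$, as long as there is one. Since $V_p(f)\le1$, this defines $N\le m$ real points. If $N=0$ we can take $r_m$ constant, so assume $N\ge1$.

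Put $I_0:=(-\infty,t_1]\cup[t_N,\infty)$ and $c_0:=f(\infty)$. Let $I_1,\dots,I_{N-1}$ be the bounded intervals $[t_i,t_{i+1}]$, {\it listed in order of non-increasing length}, and let $c_j$ be the value of $f$ at the left endpoint of $I_j$. For $0\le j<N$ we have
$$
|f-c_j|\le2\eta\ \text{ on }I_j,\qquad|f-c_j|\le1\ \text{ on }\R .
$$

{\it Step 2: close intervals carry close values.} We claim that
\begin{equation}\label{nojump}
i<j\ \text{ and }\ \dist(I_i,I_j)\le2\tau|I_j|\quad\Longrightarrow\quad|c_i-c_j|\le44\eta .
\end{equation}
Put $D:=|c_i-c_j|\le1$. We may assume that $D\ge2\eta$. Translate and dilate so that $|I_j|=1$ and the endpoint of $I_j$ nearest to $I_i$ is $0$. Each component of $I_i$ has length at least $1$, so one of the sets $I_i,I_j$ contains $[2\tau,1]$, and the other contains $[-1,-2\tau]$. Seen from the point $z$ of the imaginary axis at height $\sqrt\tau$, each of these two intervals has harmonic measure
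$$
\omega=\frac12-\frac{\arctan\sqrt\tau+\arctan2\sqrt\tau}\pi\in\Big[\frac12-\sqrt\tau,\ \frac12\Big].
$$
The function $|f-c_i|$ is at most $2\eta$ on one of them, at most $2D$ on the other, and at most $1$ elsewhere. Since $\log|f-c_i|$ is subharmonic and bounded above, $|f(z)-c_i|\le(4\eta D)^\omega$. The same holds for $c_j$. As $m^{-2}\le\eta D\le1$, we infer that
$$
D\le2(4\eta D)^\omega\le4(\eta D)^{1/2}m^{2\sqrt\tau}=4(\e\,\eta D)^{1/2}.
$$
Hence $D\le16\e\,\eta\le44\eta$.
\smallskip

{\it Step 3: approximation on $\R$.} Let $k:=\lceil2\tau^{-1}\log m\rceil$, so that $(1+\tau)^{2k}\ge m^2$. For $j\ge1$ let $x_j$ be the midpoint of $I_j$, and put
$$
\phi_j(t):=\Big(1+\Big(\frac{2(t-x_j)}{(1+\tau)|I_j|}\Big)^{2k}\Big)^{-1}.
$$
Then $0\le\phi_j\le1$ on $\R$ and $1-\phi_j\le m^{-2}$ on $I_j$. Since $1+4\tau\ge(1+\tau)^2$, we also have $\phi_j(t)\le m^{-2}$ when $\dist(t,I_j)>2\tau|I_j|$. Define
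$$
S_0:=c_0,\qquad S_j:=c_j+(1-\phi_j)(S_{j-1}-c_j),\qquad S:=S_{N-1}.
$$
Then $S$ is rational, of degree at most $2km$. With $\phi_0:=1$, we have on $\R$
$$
S=\sum_jw_jc_j,\qquad w_j:=\phi_j\prod_{l>j}(1-\phi_l)\ge0,\qquad\sum_jw_j=1 .
$$

Let $t\in I_i$. The total weight of the indices $j<i$ is $\prod_{l\ge i}(1-\phi_l(t))\le m^{-2}$. Each index $j>i$ with $\dist(t,I_j)>2\tau|I_j|$ has weight at most $m^{-2}$. Together these indices have weight at most $Nm^{-2}\le\eta$. For every other index $|f(t)-c_j|\le46\eta$, by \eqref{nojump}. Therefore $|f-S|\le47\eta$ on $\R$.
\smallskip

{\it Step 4: removal of the interior poles.} We return to the disk. Let $B$ be the finite Blaschke product whose zeros are the poles of $S$ in $\DD$. Then $h:=B(S-f)$ is in $A(\DD)$, and $\|h\|_\infty\le47\eta$. Schur's algorithm \cite{Gar}, run at the zeros of $B$, provides a rational function $s$ such that $\deg s\le\deg B$, $|s|\le\|h\|_\infty$ in $\DD$, and $(h-s)/B$ is holomorphic in $\DD$. The function
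$$
r_m:=S-\frac sB=f+\frac{h-s}B
$$
is rational, of degree at most $6km$, belongs to $A(\DD)$, and is within $94\eta$ of $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{calculus}]
We may assume that $X$ is uniformly convex, since the renorming multiplies $K$ by a factor which depends only on $X$. Let $\eps$ be given by Theorem \ref{rational} with $E=\overline\DD$, and fix $1<p<1/(1-\eps)$.

It is enough to consider $f$ with $f(1)=0$ and $V_p(f)\le1$; then $\|f\|_\infty\le1$. With the functions of Lemma \ref{approx}, put $f_1:=r_2$ and $f_l:=r_{2^l}-r_{2^{l-1}}$ for $l\ge2$. Then $f=\sum_lf_l$ uniformly on $\overline\DD$, $\deg f_l\le C2^ll^3$ and $\|f_l\|_\infty\le C2^{-l/p}$. Theorem \ref{rational}, applied to $f_l(\rho z)$, gives
$$
\|f_l(\rho T)\|\le C'K\,l^3\,2^{-l(1/p-1+\eps)}\qquad0<\rho\le1 .
$$
The right hand side is summable in $l$. For $\rho<1$ we have $f(\rho T)=\sum_lf_l(\rho T)$, by continuity of the Riesz--Dunford calculus. By dominated convergence, $f(\rho T)\to\sum_lf_l(T)$ as $\rho\to1^-$, and \eqref{Vp} follows. Linearity and multiplicativity pass to the limit.
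\end{proof}

The theorem characterizes Kreiss boundedness, and gives a weak spectral representation of the powers.

\begin{cor}
The following are equivalent for $T$ on a superreflexive space $X$:

(i) $T$ is Kreiss bounded.

(ii) For some $p>1$ and $C>0$, \eqref{Vp} holds for all polynomials.

(iii) There exists $q<\infty$ such that for every $x\in X$ and $x^*\in X^*$ there is a function $\phi$ of finite $q$-variation on $[0,2\pi]$ with
$$
\langle x^*,T^nx\rangle=\int_0^{2\pi}\e^{int}\,d\phi(t)\qquad\forall n\ge0,
$$
in the Riemann--Stieltjes sense.
\end{cor}
\begin{proof}
By the theorem, (i) implies (ii).

Assume (ii). By the Hahn--Banach theorem, $f\mapsto\langle x^*,f(T)x\rangle$ extends to a bounded functional $\ell$ on the space of all functions on $\TT$ with finite norm $\|f\|_\infty+V_p(f)$. Let $\phi(t)$ be the value of $\ell$ at the indicator of $\{\e^{i\theta}:0\le\theta<t\}$. A step function with values $\alpha_j$ on consecutive arcs has norm at most $3(\sum_j|\alpha_j|^p)^{1/p}$. By duality, $\phi$ has finite $q$-variation for $q=p/(p-1)$. The Riemann--Stieltjes sums in (iii) are values of $\ell$ at step functions which have variation at most $2\pi n$ and converge uniformly to $z^n$. By \eqref{interp} these functions converge in norm, which proves (iii).

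Assume (iii). Summation by parts and the uniform boundedness principle give $\|f(T)\|\le C(\|f\|_\infty+V_1(f))$ for polynomials. Hence $\sigma(T)\subset\overline\DD$, and by taking Taylor sums the inequality extends to $f(z)=(\lambda-z)^{-1}$, $|\lambda|>1$. This function has $V_1(f)=2\pi/(|\lambda|^2-1)$, so (i) holds.
\end{proof}

{\bf Remarks.} 1. In a Hilbert space $\delta_X(t)\ge t^2/8$, so we can take $p=1+c/K^2$ with an absolute $c>0$.

2. For $f(z)=z^n$, \eqref{Vp} gives $\|T^n\|=O(n^{1/p})$, so Theorem \ref{calculus} contains Arnold's estimate \cite{Ar1} for operators on UMD spaces. The Hilbert space examples of \cite{BM}, with growth exponents arbitrarily close to $1$, show that $p$ must depend on $K$.

\section{Ergodic properties in superreflexive spaces}

In this section $X$ is superreflexive, $T$ satisfies \eqref{KRC}, and $p$ is as in Theorem \ref{calculus}. Put $A_n^\alpha:=\binom{n+\alpha}n$. The Ces\`aro means of order $\alpha>0$ are $M_n^{(\alpha)}(T):=m_n^\alpha(T)$, where
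$$
m_n^\alpha(z):=\frac1{A_n^\alpha}\sum_{k=0}^nA_{n-k}^{\alpha-1}z^k .
$$
In particular $M_n^{(1)}(T)=M_{n+1}(T)$.

\begin{lem}\label{kernel}
Let $0<\alpha\le1$ and $s>1/\alpha$. Then $\sup_nV_s(m_n^\alpha)<\infty$, and $\|(1-z)m_n^\alpha\|_\infty\to0$.
\end{lem}
\begin{proof}
Put $S_n:=A_n^\alpha m_n^\alpha$, and let $0<|\theta|\le\pi$. The sequence $(A_j^{\alpha-1})_j$ is positive, non-increasing and $O(j^{\alpha-1})$. We split the sum $\sum_{j\le n}A_j^{\alpha-1}\e^{-ij\theta}$ at $j=1/|\theta|$ and apply Abel summation to the second part. This gives $|S_n(\e^{i\theta})|\le C|\theta|^{-\alpha}$, uniformly in $n$. Since $zS_n'(z)=\sum_{l=1}^nz^lS_{n-l}(z)$ and $A_n^\alpha\asymp n^\alpha$, we have for $n\ge1$
$$
|m_n^\alpha(\e^{i\theta})|\le C(n|\theta|)^{-\alpha},\qquad|(m_n^\alpha)'(\e^{i\theta})|\le Cn(n|\theta|)^{-\alpha}.
$$
The first estimate proves the second assertion.

On the arc $|\theta|\le1/n$ the variation of $m_n^\alpha$ is at most $2$. On each of the arcs where $2^l\le n|\theta|\le2^{l+1}$, its modulus is at most $C2^{-l\alpha}$ and its variation is at most $C2^{l(1-\alpha)}$. By \eqref{interp}, its $s$-variation there is at most $C'2^{l(1/s-\alpha)}$. The $s$-variation is subadditive over adjacent arcs, and these bounds are summable in $l\ge0$.
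\end{proof}

\begin{theo}\label{ergodic}
Let $T$ be Kreiss bounded on a superreflexive space. Then $T$ is uniformly Kreiss bounded and mean ergodic. More precisely, for $1/p<\alpha\le1$ we have
$$
\sup_{\gamma\in\TT}\ \sup_{n\ge0}\|M_n^{(\alpha)}(\gamma T)\|\le C(X,K,\alpha),
$$
and for every $\gamma\in\TT$ the means $M_n^{(\alpha)}(\gamma T)$ converge strongly to the projection on $F(\gamma T)$ along $\overline{(I-\gamma T)X}$.
\end{theo}
\begin{proof}
Since $\gamma T$ satisfies \eqref{KRC} with the same $K$, we may take $\gamma=1$. Fix $s$ with $1/\alpha<s<p$. The uniform bound follows from Lemma \ref{kernel} and \eqref{Vp}. The polynomials $(1-z)m_n^\alpha$ have bounded $s$-variations and tend to zero uniformly. By \eqref{interp} and \eqref{Vp}, $\|M_n^{(\alpha)}(T)(I-T)\|\to0$. Thus the means converge to $0$ on $\overline{(I-T)X}$, and they equal the identity on $F(T)$. We conclude by \eqref{dec}.
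\end{proof}

{\bf Remarks.} 1. The theorem shows that the Hilbert space example asked for in Problem 6 of \cite{CCEL} does not exist. It also lowers the range $\alpha>1$ of \cite{CCEL} to $\alpha>1/p$.

2. No fixed $\alpha<1$ works for all $K$. Indeed, boundedness of the means of order $\alpha$ implies $\|T^n\|=O(n^\alpha)$, and we can use again the examples of \cite{BM}.

3. The weights $\gamma^k$ in \eqref{UKB} cannot be replaced by arbitrary unimodular weights, even in Hilbert space, by an example of Arnold \cite{Ar2}.
\medskip

We now make the convergence quantitative. For Hilbert space contractions the next inequality holds with $q=2$, by Jones, Ostrovskii and Rosenblatt \cite{JOR}. For power-bounded operators on uniformly convex spaces see Avigad and Rute \cite{AR}.

\begin{theo}\label{variation}
Let $T$ satisfy \eqref{KRC} on a superreflexive space $X$. There exist $q<\infty$ and $C>0$, depending only on $X$ and $K$, such that for all $n_1<n_2<\cdots$,
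$$
\sum_k\|M_{n_{k+1}}(T)x-M_{n_k}(T)x\|^q\le C\|x\|^q\qquad\forall x\in X .
$$
\end{theo}
\begin{proof}
Write $M_n=M_n(T)=m_n(T)$, where $m_n:=m_{n-1}^1$. For $t>0$ put $u_t(z):=(1+t(1-z))^{-1}$ and $G_t:=u_t(T)$. On $\overline\DD$ we have $|u_t|^{-2}\ge1+t^2|1-z|^2$. All the constants below depend only on $X$ and $K$.

We first treat the Abel means $G_t$. For $0<t_0<\dots<t_m$ and $|z|\le1$,
$$
\sum_{j=1}^m|u_{t_{j-1}}(z)-u_{t_j}(z)|\le\int_0^\infty\frac{|1-z|\,dt}{1+t^2|1-z|^2}\le\frac\pi2 .
$$
We apply Theorem \ref{rational} to $T^*$, with $X^*$ renormed to be uniformly convex. We take $r_j:=u_{t_{j-1}}-u_{t_j}$, and as vectors we take functionals which norm $r_j(T)x$. Evaluating at $x$, we obtain, for some $\eps'>0$,
\begin{equation}\label{abelvar}
\sum_{j=1}^m\|(G_{t_{j-1}}-G_{t_j})x\|\le C'm^{1-\eps'}\|x\| .
\end{equation}

Next fix $s\in(1,p)$. The functions $m_b-m_a$ (for $a\le b$), $m_n(1-u_t)$ and $(1-m_n)u_t$ vanish at $1$. They have uniformly bounded $s$-variations, by Lemma \ref{kernel} and since $V_1(u_t)\le\pi$. Their sup norms are at most $2(1-a/b)$, $2t/n$ and $n/t$ respectively; for the last two use $m_n(1-u_t)=\frac tn(1-z^n)u_t$ and $|1-m_n|\le n|1-z|$. By \eqref{interp} and \eqref{Vp}, with $\beta:=1-s/p$ and some $C\ge1$,
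\begin{equation}\label{three}
\begin{gathered}
\|M_b-M_a\|\le C(1-a/b)^\beta,\\
\|M_n(I-G_t)\|\le C(t/n)^\beta,\qquad\|(I-M_n)G_t\|\le C(n/t)^\beta .
\end{gathered}
\end{equation}

Let $\|x\|=1$ and $0<\eta\le1$. Suppose that $a_1<b_1\le a_2<\dots\le a_J<b_J$ satisfy $\|(M_{b_j}-M_{a_j})x\|>\eta$. By \eqref{three}, $\log(b_j/a_j)\ge\kappa:=(\eta/C)^{1/\beta}$. Put $H:=(8C/\eta)^{1/\beta}$ and $\ell:=1+\lceil2\kappa^{-1}\log H\rceil$. We keep every $\ell$th pair and renumber. This leaves $J'\ge J/\ell$ pairs, with $a_{j+1}\ge H^2b_j$.

Put $t_0:=a_1/H$ and $t_j:=Hb_j$, so that $t_{j-1}\le a_j/H$. By \eqref{three}, each of the operators $(M_{b_j}-M_{a_j})(I-G_{t_{j-1}})$ and $(M_{b_j}-M_{a_j})G_{t_j}$ has norm at most $2CH^{-\beta}=\eta/4$. Hence
$$
\eta/2\le\|(M_{b_j}-M_{a_j})(G_{t_{j-1}}-G_{t_j})x\|\le C\|(G_{t_{j-1}}-G_{t_j})x\| .
$$
Now \eqref{abelvar} gives $J'\le(2CC'/\eta)^{1/\eps'}$, so $J\le\ell J'\le C''\eta^{-q_0}$ for some $q_0<\infty$. All the increments have norm at most $C$. Summing over $\eta=2^{-l}$, $l\ge0$, we obtain the assertion for every $q>q_0$.
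\end{proof}

Since the constants depend only on $X$ and $K$, we can pass to continuous time. In a general Banach space the next result fails badly: the semigroup may grow exponentially \cite{EZ}.

\begin{cor}
Let $A$ generate a $C_0$-semigroup $(S(t))_{t\ge0}$ on a superreflexive space $X$. Assume that, for some $K\ge1$, $R(\lambda,A)$ exists and $\|R(\lambda,A)\|\le K/\operatorname{Re}\lambda$ whenever $\operatorname{Re}\lambda>0$. Then the averages $W_t:=\frac1t\int_0^tS(s)\,ds$ are bounded by a constant $C(X,K)$, and converge strongly as $t\to\infty$.
\end{cor}
\begin{proof}
For $h>0$ put $T_h:=(I-hA)^{-1}$. The identity
$$
R(\lambda,T_h)=\lambda^{-1}I+\lambda^{-2}R(1-1/\lambda,hA)\qquad|\lambda|>1
$$
shows that $T_h$ satisfies \eqref{KRC}. By Euler's exponential formula, $T_{t/n}^{\lfloor ns/t\rfloor}x\to S(s)x$ boundedly for $0<s\le t$. Hence $M_n(T_{t/n})\to W_t$ strongly, and Theorem \ref{ergodic} bounds $\|W_t\|$.

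For $h<1$ we have $I-u_{1/h-1}(T_h)=(1-h)(I-T_1)$. We apply \eqref{three} to $T_h$ with $h=t/n$, and let $n\to\infty$. This gives $\|W_t(I-T_1)\|\le Ct^{-\beta}$. Since $W_t$ is the identity on $F(T_1)=\ker A$, convergence follows from \eqref{dec} for $T_1$.
\end{proof}

\section{Ergodic properties without superreflexivity}

In this section we first show that superreflexivity is necessary in Theorems \ref{calculus} and \ref{ergodic}. It thus plays for Kreiss bounded operators the role which reflexivity plays in \cite{FLW} for power-bounded ones.

\begin{theo}\label{charact}
The following are equivalent for a Banach space $X$:

(i) $X$ is superreflexive.

(ii) Every Kreiss bounded operator on a closed subspace of $X$ satisfies \eqref{Vp} for all polynomials, with some $p>1$ and $C>0$.

(iii) Every Kreiss bounded operator on a closed subspace of $X$ is uniformly Kreiss bounded.

(iv) Every Kreiss bounded operator on a closed subspace of $X$ is mean ergodic.
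\end{theo}

We need finite bases which are as conditional as possible. Their existence in non-superreflexive spaces is essentially known; see James \cite{Ja} and Albiac, Ansorena and Wojtaszczyk \cite{AAW}. We prove the form which we use.

\begin{lem}\label{basis}
Let $Y$ be a Banach space which is not superreflexive, and let $n\ge1$. There exist $e_1,\dots,e_{2n}\in Y$ and $\varphi\in Y^*$ with
$$
\Big\|\sum_{l=1}^{2n}e_l\Big\|\le2,\qquad\|\varphi\|\le16,\qquad\varphi(e_l)=(-1)^{l+1},
$$
such that $\|\sum_{l\le k}\beta_le_l\|\le100\|\sum_{l\le2n}\beta_le_l\|$ for all scalars $\beta_l$ and all $k\le2n$.
\end{lem}
\begin{proof}
Let $Z$ be a non-reflexive space which is finitely representable in $Y$. Choose $\xi\in Z^{**}$ with $\|\xi\|<1$ and $\dist(\xi,Z)>1/2$. We choose inductively finite sets $\Gamma_0\subset\Gamma_1\subset\cdots$ in the unit ball of $Z^*$ and vectors $z_1,z_2,\dots$ in the unit ball of $Z$. The set $\Gamma_k$ is chosen so that $\|y\|\le2\max_{z^*\in\Gamma_k}|\langle y,z^*\rangle|$ on the span of $\xi,z_1,\dots,z_k$. Then Helly's lemma provides $z_{k+1}$ which agrees with $\xi$ on $\Gamma_k$. For every finite sum and every $k\ge0$ we obtain
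$$
\Big\|\sum_{i\le k}a_iz_i+\Big(\sum_{i>k}a_i\Big)\xi\Big\|\le2\Big\|\sum_ia_iz_i\Big\| .
$$
Hence $|\sum_{i>k}a_i|\le4\|\sum_ia_iz_i\|$ and $\|\sum_{i\le k}a_iz_i\|\le6\|\sum_ia_iz_i\|$. By finite representability, there are $x_1,\dots,x_{2n+1}$ in the unit ball of $Y$ such that every $y=\sum_ia_ix_i$ satisfies
$$
\Big|\sum_{i>k}a_i\Big|\le8\|y\|,\qquad\Big\|\sum_{i\le k}a_ix_i\Big\|\le12\|y\|\qquad\forall k\ge0 .
$$

For $1\le j\le n$ put $e_{2j-1}:=x_j$ and $e_{2j}:=x_{n+j}-x_{n+j+1}-x_j$. Then $\sum_le_l=x_{n+1}-x_{2n+1}$. The functional $\varphi(y):=a_1+\dots+a_n$, extended to $Y$ by the Hahn--Banach theorem, has the required properties.

If $y=\sum_l\beta_le_l=\sum_ia_ix_i$, then $\beta_{2k}=a_{n+1}+\dots+a_{n+k}$, so $|\beta_{2k}|\le16\|y\|$. Moreover,
$$
\sum_{l\le2k}\beta_le_l=\sum_{i\le k}a_ix_i+\sum_{n<i\le n+k}a_ix_i-\beta_{2k}x_{n+k+1},
$$
which has norm at most $52\|y\|$. Removing the term $\beta_{2k}e_{2k}$ changes the norm by at most $48\|y\|$.
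\end{proof}

\begin{proof}[Proof of Theorem \ref{charact}]
By Theorems \ref{calculus} and \ref{ergodic}, (i) implies the other conditions. Each of the properties in (ii), (iii) and (iv) implies Ces\`aro boundedness (for (ii) use Lemma \ref{kernel}). So we assume that $X$ is not superreflexive, and construct a Kreiss bounded operator on a closed subspace which is not Ces\`aro bounded.

No closed subspace of finite codimension in $X$ is superreflexive. Put $Y_1:=X$. Given $Y_n$, choose a block $(e_{n,l})_{l\le2n}$ in $Y_n$ and a functional $\varphi_n$ by Lemma \ref{basis}, and extend $\varphi_n$ to $X$ with the same norm. Then intersect $Y_n$ with the kernels of finitely many norming functionals, to get $Y_{n+1}$ such that $\|y\|\le2\|y+y'\|$ for $y$ in the span of the first $n$ blocks and $y'\in Y_{n+1}$. In the lexicographic order, the vectors $e_{n,l}$ form a basis of their closed span $Y$, with constant at most $402$.

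Put $N_1:=4$, $N_{n+1}:=(2n+3)N_n$ and $\theta_{n,l}:=\pi(2n+1-l)/N_n$. These angles lie in $(0,\pi/2]$ and decrease along the basis. By Abel summation, every $f$ of bounded variation on $\TT$ defines a diagonal operator $e_{n,l}\mapsto f(\e^{i\theta_{n,l}})e_{n,l}$ on $Y$, of norm at most $402(\|f\|_\infty+V_1(f))$. Let $T$ correspond to $f(z)=z$. Taking $f(z)=(\lambda-z)^{-1}$, we see that $T$ is Kreiss bounded.

The eigenvalue of $M_{N_n}(T)$ at $e_{n,l}$ is $0$ for $l$ odd, and $(1+i\cot(\theta_{n,l}/2))/N_n$ for $l$ even. Since $\cot(\theta/2)\ge\pi/(2\theta)$ on $(0,\pi/2]$,
$$
32\|M_{N_n}(T)\|\ge\Big|\varphi_n\Big(M_{N_n}(T)\sum_{l=1}^{2n}e_{n,l}\Big)\Big|\ge\sum_{j=1}^n\frac1{2(2j-1)} .
$$
The last sum tends to infinity, so $T$ is not Ces\`aro bounded.
\end{proof}

\begin{cor}
There exists a Kreiss bounded operator on a reflexive space which is not Ces\`aro bounded, hence not mean ergodic.
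\end{cor}
\begin{proof}
Use the above construction in the $\ell^2$-sum of the spaces $\ell^1_n$, which is reflexive but not superreflexive.
\end{proof}

This is the reflexive example asked for in Problem 6 of \cite{CCEL}. We finally show that in reflexive spaces unbounded averages are the only obstruction.

\begin{theo}\label{reflexive}
Let $T$ be Kreiss bounded on a reflexive space $X$. Then $T^n/n\to0$ strongly. Consequently, $T$ is mean ergodic if and only if it is Ces\`aro bounded. In particular, every uniformly Kreiss bounded operator on a reflexive space is mean ergodic.
\end{theo}
\begin{proof}
Fix $x\in X$. Restricting $T$ to the closed span of the orbit of $x$, we may assume that $X$ is separable. For $\gamma\in\TT$, the Abel means $(s-1)\gamma R(s\gamma,T)$ of $\bar\gamma T$ converge strongly, as $s\to1^+$, to a projection $P_\gamma$ on $\ker(\gamma I-T)$, and $\|P_\gamma\|\le K$.

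If $v,v'$ are unit eigenvectors for distinct eigenvalues $\gamma,\gamma'\in\TT$, then $P_\gamma(v-v')=v$, so $\|v-v'\|\ge1/K$. By separability, $P_\gamma=0$ for all but countably many $\gamma$.

Let $s=1+1/n$, and let $d\gamma$ be the normalized Lebesgue measure on $\TT$. We have $T^nx=\int_\TT(s\gamma)^{n+1}R(s\gamma,T)x\,d\gamma$ and $s^{n+1}\le4$, so
$$
\frac{\|T^nx\|}n\le4\int_\TT\|(s-1)R(s\gamma,T)x\|\,d\gamma .
$$
The integrand is at most $K\|x\|$ and tends to zero almost everywhere. Hence $T^nx/n\to0$. It follows that $M_n(T)\to0$ strongly on $(I-T)X$. If $T$ is Ces\`aro bounded, mean ergodicity now follows from \eqref{dec}.
\end{proof}

{\bf Remark.} The theorem answers the main question of Problem 5 of \cite{CCEL}. The separation of eigenvectors goes back to Jamison \cite{Jam}, for power-bounded operators. The estimate of $T^nx$ is in the spirit of Nevanlinna \cite{Ne}, who obtained $\|T^n\|=o(n)$ under \eqref{KRC} when $\sigma(T)\cap\TT$ has measure zero.

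\section{Problems}

1. Are subspaces needed in Theorem \ref{charact} when $X$ has a basis? For the characterization of reflexivity in \cite{FLW} they are not.
\smallskip

2. Let $T$ be Kreiss bounded on a superreflexive space. Can its powers be written as $T^n=QW^nJ$, with $J$ and $Q$ bounded and $W$ trigonometrically well-bounded on another superreflexive space? This would explain why $T$ has the same type of calculus as the operators of \cite{Be}.
\smallskip

3. For $X=L^r$ with $1<r<\infty$, $r\ne2$, what is the supremum of the exponents $p$ allowed in Theorem \ref{calculus}, as a function of $K$?

\end{document}
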